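\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}
\newcommand{\cM}{\mathcal M}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\fS}{\mathfrak S}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[A $T(1)$ theorem without kernels]{A $T(1)$ theorem without kernels: from weak to strong type in Rubio de Francia's theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $T$ be a linear operator, with no assumption on its kernel. We prove that the growth of its norm on $L^p(w)$, in terms of the Muckenhoupt constant of $w$, is determined by the action of $T$ on the functions $w^{1-p'}\chi_Q$ and of its transpose on the functions $w\chi_Q$. Hence weak-type $A_p$ bounds for $T$ and its transpose give the strong-type bound with no loss. This was known for positive operators and for Calder\'on-Zygmund operators, where it is the reduction behind the $A_2$ theorem. The result extends to sublinear and multilinear operators, and to off-diagonal, limited range and two-weight classes. In particular, every convolution operator has the same optimal $A_2$ bound in the weak and in the strong sense. We also show that the uniformity in the weight which is assumed in extrapolation theorems holds automatically.
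\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

The extrapolation theorem of Rubio de Francia \cite{R}, published in 1984, reduces the weighted theory of an operator to one exponent. Write
$$
\|w\|_{A_p}=\sup_Q\bigg(\frac1{|Q|}\int_Qw\bigg)\bigg(\frac1{|Q|}\int_Qw^{1-p'}\bigg)^{p-1},\qquad \|w\|_{A_1}=\Big\|\frac{Mw}{w}\Big\|_\infty,
$$
where $M$ is the Hardy-Littlewood maximal operator. The sharp form of the theorem (\cite{DGPP}, \cite[Theorem 3.1]{D}) reads as follows. Let $1\le q<\infty$ and let $\varphi$ be nondecreasing. If $\|g\|_{L^q(w)}\le\varphi(\|w\|_{A_q})\|f\|_{L^q(w)}$ for all $w\in A_q$, then, for $1<p<\infty$ and $w\in A_p$,
\begin{equation}\label{extra}
\|g\|_{L^p(w)}\le C\varphi\Big(C\|w\|_{A_p}^{\max(1,\frac{q-1}{p-1})}\Big)\|f\|_{L^p(w)}.
\end{equation}

Carro, Soria and Torres \cite{CST} developed the theory from a weak-type hypothesis. They bound the distribution function of $Tf$ by that of $Mf$ plus an integral term, deduce weak-type inequalities, and return to the strong type by interpolation. This last step does not preserve $\varphi$, and no argument based on the weak type of $T$ alone can do so: the weak-type norm of $M$ on $L^p(w)$ grows like $\|w\|_{A_p}^{1/p}$, and its strong-type norm like $\|w\|_{A_p}^{1/(p-1)}$ (see \cite{B}).

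For special operators the loss is avoided by looking at the transpose $T^t$ as well. Sawyer \cite{S2} proved that the norm of a fractional integral is comparable to the sum of its weak-type norm and that of its transpose. Lacey, Moen, P\'erez and Torres \cite{LMPT} combined this with weak-type extrapolation to find the sharp bounds for these operators. For Calder\'on-Zygmund operators, P\'erez, Treil and Volberg \cite{PTV} proved that
\begin{equation}\label{ptv}\|T\|_{L^2(w)}\lesssim\|w\|_{A_2}+\|T\|_{L^2(w)\to L^{2,\infty}(w)}+\|T^t\|_{L^2(w^{-1})\to L^{2,\infty}(w^{-1})},
\end{equation}
which was the starting point of Hyt\"onen's proof of the $A_2$ conjecture \cite{H}. There are related theorems for positive dyadic operators, well localized operators, maximal truncations and bilinear fractional integrals (see \cite{LSU,NTV2,HLM,LS}). All of them are proved through testing conditions, and all use the positivity, the smoothness or the localization of a kernel. Many operators bounded on every $L^p(w)$ have none of these properties, and their norms grow differently. For instance, the optimal power of $\|w\|_{A_2}$ has recently been found to be $3/2$ for rough singular integrals \cite{rough} and $2$ for Marcinkiewicz multipliers \cite{marc}.

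Our purpose is to show that the kernel is not needed. Let $T$ be any linear operator, let $1<p<\infty$, and write $\sigma=w^{1-p'}$. Suppose that, for every $w\in A_p$ and every cube $Q$,
\begin{equation}\label{test}
\begin{aligned}
\|\chi_Q\,T(\sigma\chi_Q)\|_{L^p(w)}&\le\varphi(\|w\|_{A_p})\,\sigma(Q)^{1/p},\\
\|\chi_Q\,T^t(w\chi_Q)\|_{L^{p'}(\sigma)}&\le\varphi(\|w\|_{A_p})\,w(Q)^{1/p'}.
\end{aligned}
\end{equation}
We prove (Theorem \ref{classical}) that then, for every $w\in A_p$,
\begin{equation}\label{strong}
\|Tf\|_{L^p(w)}\le C\varphi(C\|w\|_{A_p})\,\|f\|_{L^p(w)},
\end{equation}
where $C$ depends only on $p$ and the dimension. The conditions (\ref{test}) are necessary, and they follow from the weak-type inequalities for $T$ and $T^t$. So the optimal strong-type bound of every linear operator is the larger of two weak-type bounds. As far as we know, no result of this kind was available outside the classes of operators mentioned above. The general statement (Theorem \ref{general}) concerns multilinear forms, and includes the off-diagonal, limited range and two-weight classes.

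In the classical arguments, the kernel serves to replace a function by its average on a stopping cube. We change the weight instead. If $f$ is large only away from the support of $g$, we multiply $\sigma$ by a maximal function of $f/\sigma$. The new weight dominates $f$, has a comparable $A_p$ constant, and is essentially unchanged on the support of $g$. Thus $f$ becomes a test function, for a different weight. Such changes of weight go back to Garc\'{\i}a-Cuerva's proof of the extrapolation theorem \cite{GC}. The other ingredients also have known models: the Coifman-Rochberg lemma \cite{CR}, maximal functions normalized by enlarged cubes \cite{NTV1}, parallel stopping cubes (see \cite{H2}), Lerner's recursion with tripled cubes \cite{Le}, and decoupling by random selection \cite{BT}.

The method uses the hypothesis for a whole class of weights. Unlike (\ref{ptv}), our theorem is therefore not a statement about one weight at a time, and such a statement would be false (see Remarks \ref{limits}). In the multilinear case we only treat Banach target spaces.

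Section \ref{S:main} contains the testing theorems and Section \ref{S:appl} their applications. In Section \ref{S:unif} we show that the existence of a function $\varphi$, a standing assumption in \cite{CST} and in the extrapolation literature, follows from boundedness for each separate weight.

Functions are real valued, and $L^\infty_c$ is the space of bounded functions of compact support in $\mathbb R^n$. Cubes are open, with sides parallel to the axes; $\ell(Q)$ is the side length and $cQ$ the concentric dilate. A weight is a locally integrable function which is positive almost everywhere. We call it \emph{regular} if both it and its reciprocal are locally bounded. Operators are defined on $L^\infty_c$, and testing conditions will only be required for regular weights. The function $\varphi$ is always nondecreasing. In Sections \ref{S:main} and \ref{S:appl}, the constant $C$ and the constants implicit in $\lesssim$ depend only on $n$ and the exponents.

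\section{Main results on testing conditions}\label{S:main}

Fix $m\ge1$ and exponents $1\le r_j<p_j<\infty$, $0\le j\le m$, such that $\sum_j1/p_j\ge1$. Put
$$
q_j=\frac{p_j}{r_j},\qquad \theta_j=\frac1{r_j}-\frac1{p_j},\qquad\Theta=\sum_j\theta_j .
$$
For a tuple of weights $\vec\sigma=(\sigma_0,\dots,\sigma_m)$, let
$$
\|\vec\sigma\|=\sup_Q\prod_j\Big(\frac{\sigma_j(Q)}{|Q|}\Big)^{\theta_j},\qquad
\Pi\vec\sigma=\prod_j\sigma_j^{\theta_j},
$$
$$
\|f\|_{j,\sigma_j}=\bigg(\int_{\mathbb R^n}|f|^{p_j}\sigma_j^{1-q_j}\bigg)^{1/p_j}.
$$
Let $\Lambda$ be any $(m+1)$-linear form on $L^\infty_c$. The model case is $m=1$, $r_0=r_1=1$, $p_0=p'$, $p_1=p$, $\vec\sigma=(w,w^{1-p'})$ and $\Lambda(f_0,f_1)=\int f_0\,Tf_1$. There $\Pi\vec\sigma=1$, $\|\vec\sigma\|=\|w\|_{A_p}^{1/p}$, and the two norms are those of $L^{p'}(w^{1-p'})$ and $L^p(w)$.

\begin{definition}
$N(\vec\sigma)$ is the least constant such that
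\begin{equation}\label{form}
|\Lambda(f_0,\dots,f_m)|\le N(\vec\sigma)\prod_j\|f_j\|_{j,\sigma_j}
\end{equation}
for all $f_j\in L^\infty_c$. If $\vec\sigma$ is regular, the \emph{testing constant} $S(\vec\sigma)$ is the least constant for which (\ref{form}) holds whenever all the $f_j$ vanish outside a cube $Q$ and one of them is $f_i=\sigma_i^{1/r_i}\chi_Q$.
\end{definition}

Clearly $S(\vec\sigma)\le N(\vec\sigma)$. Until the end of the proof of Theorem \ref{general} we fix a regular $\vec\sigma$ with $\|\vec\sigma\|<\infty$, and we assume that
\begin{equation}\label{defS}
\fS=\sup\big\{S(\vec\tau):\ \vec\tau\text{ regular},\ \Pi\vec\tau=\Pi\vec\sigma,\ \|\vec\tau\|\le3K\|\vec\sigma\|\big\}
\end{equation}
is finite. Here $K\ge1$ is a constant, depending only on $n$ and the exponents, which is chosen in the proof of Lemma \ref{separated}.

\subsection{Perturbation of the weights}

Let $\vec\tau$ be regular, with $\Pi\vec\tau=\Pi\vec\sigma$ and $\|\vec\tau\|\le K\|\vec\sigma\|$. If $g_0,\dots,g_m\in L^\infty_c$ vanish outside a cube $Q$, then for every $i$
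\begin{equation}\label{bounded}
|\Lambda(\vec g)|\lesssim\fS\,\|g_i\tau_i^{-1/r_i}\|_\infty\,\tau_i(Q)^{1/p_i}\prod_{j\ne i}\|g_j\|_{j,\tau_j}.
\end{equation}
To see this, let $g_i=\phi\,\tau_i^{1/r_i}$ with $|\phi|\le\chi_Q$, and write
$$
g_i=(2+\phi)\tau_i^{1/r_i}\chi_Q-2\tau_i^{1/r_i}\chi_Q .
$$
The second term is a multiple of a test function for $\vec\tau$. The first is a test function for the tuple in which $\tau_i$ is multiplied by $(2+\phi)^{r_i}$, and one other weight $\tau_l$ by $(2+\phi)^{-r_i\theta_i/\theta_l}$. This tuple is admissible in (\ref{defS}), and its weights are comparable to those of $\vec\tau$.

Taking $\vec\tau=\vec\sigma$ in (\ref{bounded}), we see that $\Lambda$ is continuous, in each variable, under bounded almost everywhere convergence of functions supported in a fixed cube.

The doubling constants of the weights $\sigma_j$ must not enter our estimates, so we replace the measure of a cube by a larger quantity. Put $\kappa=\Theta/\min_j\theta_j>1$ and
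$$
\wt\sigma_j(R)=\sup_{R'\supset R}\Big(\frac{|R|}{|R'|}\Big)^\kappa\sigma_j(R'),
$$
where $R$ and $R'$ are cubes. Then $\sigma_j(R)\le\wt\sigma_j(R)$, and
\begin{equation}\label{doubling}
\wt\sigma_j(R')\le(|R'|/|R|)^\kappa\,\wt\sigma_j(R)\qquad\text{if }R\subset R'.
\end{equation}
Fix $1<s<\min_jq_j$ and define, for bounded $G\ge0$,
$$
\av{G}_{j,R}=\bigg(\frac1{\wt\sigma_j(R)}\int_RG^s\sigma_j\bigg)^{1/s},\qquad \cM_jG(x)=\sup_{R\ni x}\av{G}_{j,R}.
$$

\begin{lemma}\label{maximal}
For every cube $R$ and every bounded $G\ge0$:
\begin{enumerate}
\item[(a)] $\prod_j\wt\sigma_j(R)^{\theta_j}\lesssim\|\vec\sigma\|\,|R|^\Theta$.
\item[(b)] $\av G_{j,R}\le(|R'|/|R|)^\kappa\av G_{j,R'}$ if $R\subset R'$.
\item[(c)] $G\le\cM_jG\le\|G\|_\infty$ almost everywhere, and $\|\cM_jG\|_{L^{q_j}(\sigma_j)}\lesssim\|G\|_{L^{q_j}(\sigma_j)}$.
\item[(d)] The function $h=1+\cM_jG$ satisfies $\int_Rh\,\sigma_j\lesssim\wt\sigma_j(R)\inf_Rh$.
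\end{enumerate}
\end{lemma}

\begin{proof}
Take cubes $R_j\supset R$, and let $R_l$ be the largest. All of them lie in $3R_l$, and $\kappa\theta_l\ge\Theta$. Hence
$$
\prod_j\Big(\frac{|R|}{|R_j|}\Big)^{\kappa\theta_j}\sigma_j(R_j)^{\theta_j}\le\Big(\frac{|R|}{|R_l|}\Big)^{\Theta}\|\vec\sigma\|\,|3R_l|^\Theta .
$$
This gives (a), and shows that $\wt\sigma_j(R)$ is finite. Part (b) follows from (\ref{doubling}).

The bound $\cM_jG\le\|G\|_\infty$ is clear. Since $\sigma_j(3R)\lesssim\wt\sigma_j(R)$, Vitali's covering lemma shows that $\cM_j$ is of weak type $(s,s)$ with respect to $\sigma_j$, with a constant independent of the weight. Interpolation gives the bound on $L^{q_j}(\sigma_j)$. Next,
$$
\frac{\wt\sigma_j(R)}{|R|}=\sup_{R'\supset R}\Big(\frac{|R|}{|R'|}\Big)^{\kappa-1}\frac{\sigma_j(R')}{|R'|}.
$$
When $R$ shrinks to a point $x$, the cubes with $\ell(R')\ge\delta$ contribute $O(|R|^{\kappa-1})$ to this supremum, for each fixed $\delta>0$. So the supremum tends to $\sigma_j(x)$ if $x$ is a Lebesgue point of $\sigma_j$. It follows that $G\le\cM_jG$ almost everywhere.

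To prove (d), note that the weak type and Kolmogorov's inequality give
$$
\int_R\cM_j(G\chi_{3R})\,\sigma_j\lesssim\sigma_j(R)^{1-1/s}\,\wt\sigma_j(3R)^{1/s}\av G_{j,3R}\lesssim\wt\sigma_j(R)\inf_R\cM_jG .
$$
A cube $R'$ which meets both $R$ and the complement of $3R$ satisfies $R\subset3R'$. By (b), therefore, $\cM_j(G\chi_{(3R)^c})\lesssim\inf_R\cM_jG$ on $R$.
\end{proof}

The next lemma takes the place of the kernel estimates. It only involves averages over cubes which meet the supports of two different functions.

\begin{lemma}\label{separated}
Let $g_0,\dots,g_m\in L^\infty_c$ vanish outside subsets $E_0,\dots,E_m$ of a cube $Q$, and put $G_j=|g_j|^{r_j}/\sigma_j$. Suppose that for each $j$ there are an index $\pi(j)\ne j$ and a measurable function $\mu_j$ on $Q$, bounded below by a positive constant, such that
\begin{equation}\label{sep}
\av{G_j}_{j,R}\le\mu_j(x)\qquad\text{whenever }x\in R\cap E_j\text{ and }R\cap E_{\pi(j)}\ne\emptyset .
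\end{equation}
If one of these functions, say $\mu_i$, is constant, then
$$
|\Lambda(\vec g)|\lesssim\fS\prod_j\bigg(\int_Q(\mu_j+\cM_jG_j)\,\mu_j^{q_j-1}\sigma_j\bigg)^{1/p_j}.
$$
\end{lemma}

\begin{proof}
Put $h_j=1+\cM_j(G_j/\mu_j)$, which is a bounded function. By (\ref{sep}), $\av{G_j/\mu_j}_{j,R}\le1$ if $R$ meets $E_{\pi(j)}$. Hence $h_j\le2$ on $E_{\pi(j)}$. Define the regular weights
$$
\tau_j=\sigma_j\,h_j\prod_{l:\,\pi(l)=j}h_l^{-\theta_l/\theta_j}.
$$
Then $\Pi\vec\tau=\Pi\vec\sigma$. By Lemma \ref{maximal}(d), for every cube $R$,
$$
\tau_j(R)^{\theta_j}\lesssim\wt\sigma_j(R)^{\theta_j}\big(\inf_Rh_j\big)^{\theta_j}\prod_{l:\,\pi(l)=j}\big(\inf_Rh_l\big)^{-\theta_l}.
$$
When we multiply over $j$ the infima cancel, and Lemma \ref{maximal}(a) gives $\|\vec\tau\|\le K\|\vec\sigma\|$. This is the choice of $K$.

If $\pi(l)=j$, then $h_l\le2$ on $E_j$. Therefore $\tau_j\gtrsim\sigma_jh_j\ge|g_j|^{r_j}/\mu_j$ almost everywhere on $E_j$. It follows that
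$$
\|g_i\tau_i^{-1/r_i}\|_\infty\lesssim\mu_i^{1/r_i},\qquad
\|g_j\|_{j,\tau_j}^{p_j}\lesssim\int_QG_j\,\mu_j^{q_j-1}\sigma_j .
$$
Also, $\tau_i\le\sigma_ih_i$, so that
$$
\mu_i^{q_i}\tau_i(Q)\le\int_Q(\mu_i+\cM_iG_i)\,\mu_i^{q_i-1}\sigma_i .
$$
Now apply (\ref{bounded}) and use that $G_j\le\cM_jG_j$.
\end{proof}

\subsection{Stopping cubes}

Let $f_0,\dots,f_m\in L^\infty_c$, none of them zero, be supported in a cube $Q_0$. Put
$$
F_j=|f_j|^{r_j}/\sigma_j,\qquad H_j=\cM_jF_j,\qquad\lambda_j(R)=\sup_{R'\supset R}\av{F_j}_{j,R'} .
$$
Thus $0<\lambda_j(R)\le H_j(x)\le\|F_j\|_\infty$ for $x\in R$, and $\lambda_j(R)$ can only increase when $R$ shrinks. Moreover,
\begin{equation}\label{slow}
\lambda_j(R)\lesssim\lambda_j(5Q)\qquad\text{if }R\cap5Q\ne\emptyset\text{ and }\ell(R)\ge\ell(Q)/2 .
\end{equation}
This follows from Lemma \ref{maximal}(b), because $5Q\subset21R'$ for every $R'\supset R$.

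From now on, dyadic cubes are those obtained from $Q_0$ by repeated bisection, and we disregard the null set formed by their boundaries. For a dyadic cube $Q$, let $a_j(Q)$ be the integer part of $\log_2\lambda_j(5Q)$. By (\ref{slow}) there is an integer $c\lesssim1$ such that
\begin{equation}\label{levels}
a_j(Q)\le a_j(Q')+c\qquad\text{if }3Q\cap3Q'\ne\emptyset\text{ and }\ell(Q)\ge\ell(Q')/2 .
\end{equation}

Let $\cF_{j,t}$ be the family of maximal dyadic cubes with $a_j\ge t$. Suppose that $P,P'\in\cF_{j,t}$ and $3P\cap3P'\ne\emptyset$. Then $\ell(P')\ge\ell(P)/4$. Otherwise the dyadic parent $\widehat P'$ of $P'$ would satisfy $5\widehat P'\subset5P$, and hence $a_j(\widehat P')\ge t$, against maximality. Consequently,
\begin{equation}\label{whitney}
\text{for }P\in\cF_{j,t},\ 3P\text{ meets at most $C$ of the cubes }3P',\ P'\in\cF_{j,t}.
\end{equation}

We build a tree $\cT$ of dyadic cubes in which the functions take turns. Its root is $Q_0$. A cube $Q$ of generation $k$ has \emph{type} $i$, where $0\le i\le m$ and $i\equiv k$ modulo $m+1$. Its \emph{children} are the maximal dyadic cubes $P\subset Q$ with $a_i(P)>a_i(Q)$. By (\ref{levels}), applied to $P$ and its dyadic parent, every child satisfies
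\begin{equation}\label{child}
P\in\cF_{i,a_i(Q)+1},\qquad a_i(Q)<a_i(P)\le a_i(Q)+c .
\end{equation}
There are finitely many generations, since $a_0$ is bounded and increases every $m+1$ steps.

Let $Q\in\cT$ have type $i$, and let $E_Q$ be the part of $Q$ not covered by its children. We say that a cube $R$ is \emph{low} for $Q$ if $\lambda_i(R)\le C_0\lambda_i(5Q)$. We can choose $2\le C_0\lesssim1$ so that $R$ is low in each of the following cases:
\begin{enumerate}
\item[(L1)] $R$ meets $E_Q$.
\item[(L2)] $R$ meets $2P$ for a child $P$ of $Q$, and $\ell(R)\ge\ell(P)/2$.
\end{enumerate}
Indeed, in the first case $R\supset5Q'$ for a small dyadic cube $Q'\subset Q$ which contains a point of $E_Q$, and $a_i(Q')=a_i(Q)$. In the second case we use (\ref{slow}) and (\ref{child}). For every $j$ and every $x\in3Q$, define
$$
\mu_{j,Q}(x)=\sup\{\lambda_j(R):\ x\in R,\ R\text{ low for }Q\}.
$$
This function is lower semicontinuous, and $\lambda_j(5Q)\le\mu_{j,Q}\le H_j$ on $3Q$.

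\begin{lemma}\label{packing}
For every $j$ and every $x$,
$$
\sum_{Q\in\cT:\ x\in3Q}\mu_{j,Q}(x)^{q_j-1}\lesssim H_j(x)^{q_j-1}.
$$
\end{lemma}

\begin{proof}
In this proof we only count cubes $Q\in\cT$ with $x\in3Q$. We first claim that, for each $j$ and each integer $t$, at most $C$ of them have $a_j(Q)=t$.

For $P\ne Q_0$, let $P^*$ be its parent in $\cT$; note that $x\in3P^*$ if $x\in3P$. By (\ref{whitney}) and (\ref{child}), each cube has at most $C$ children that count, and
\begin{equation}\label{own}
\#\{P:\ P^*\text{ has type }l,\ a_l(P)=t\}\lesssim1\qquad\text{for all }l\text{ and }t .
\end{equation}
For $0\le d\le m$, let $n_d$ be the supremum over $t$ of the number of cubes $P$ such that $a_j(P)=t$ and $P^*$ has type $j+d$, modulo $m+1$. By (\ref{own}), $n_0\lesssim1$. Let $d\ge1$ and $l\equiv j+d$, fix $t$, and divide the cubes in question into two groups.

The first group consists of those with $a_j(P^*)\ge t-c$. Here $P^*$ is $Q_0$ or has a parent of type $l-1$, and $t-c\le a_j(P^*)\le t$. So this group has at most $C(n_{d-1}+1)$ elements.

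Let $P_1$ and $P_2$ belong to the second group, where $a_j(P^*)<t-c$. Since $a_j(P_1)>a_j(P_2^*)+c$, (\ref{levels}) forces $\ell(P_2^*)>\ell(P_1)$. By (\ref{child}) and (\ref{levels}),
$$
a_l(P_2)\le a_l(P_2^*)+c\le a_l(P_1)+2c .
$$
Hence $a_l$ takes at most $2c+1$ values on this group, which has at most $C$ elements by (\ref{own}). Thus $n_d\lesssim n_{d-1}+1$, and the claim follows.

Since $\lambda_j(5Q)\le H_j(x)$, the claim and a geometric series give
\begin{equation}\label{geom}
\sum_{Q\in\cT:\ x\in3Q}\lambda_j(5Q)^{q_j-1}\lesssim H_j(x)^{q_j-1}.
\end{equation}
Now fix a type $i$, and list the cubes of that type as $Q_1,\dots,Q_J$, in increasing order of $a_i$. By the claim, there is an integer $L\lesssim1$ such that $\lambda_i(5Q_{k+L})>C_0\lambda_i(5Q_k)$ for $k\le J-L$. A cube $R\ni x$ which is low for $Q_k$ is therefore not contained in $5Q_{k+L}$. As $x\in3Q_{k+L}$, it has $\ell(R)\ge\ell(Q_{k+L})$. By (\ref{slow}),
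$$
\mu_{j,Q_k}(x)\lesssim\lambda_j(5Q_{k+L}),\qquad k\le J-L .
$$
We sum these terms by means of (\ref{geom}), and bound each of the last $L$ terms by $H_j(x)^{q_j-1}$.
\end{proof}

For $Q\in\cT$, put
$$
\Lambda_Q=\Lambda(f_0\chi_Q,f_1\chi_{3Q},\dots,f_m\chi_{3Q}),\qquad
\Delta_Q=\Lambda_Q-\sum_{P\text{ child of }Q}\Lambda_P .
$$
By (\ref{bounded}) and the condition $\sum_j1/p_j\ge1$, we have $|\Lambda_Q|\le A|Q|$ with some finite $A$ which does not depend on $Q$. So all these series converge absolutely, and
\begin{equation}\label{telescope}
\Lambda(f_0,\dots,f_m)=\Lambda_{Q_0}=\sum_{Q\in\cT}\Delta_Q .
\end{equation}

\begin{lemma}\label{local}
For every $Q\in\cT$,
\begin{equation}\label{loc}
|\Delta_Q|\lesssim\fS\prod_j\bigg(\int_{3Q}H_j\,\mu_{j,Q}^{q_j-1}\sigma_j\bigg)^{1/p_j}.
\end{equation}
\end{lemma}

\begin{proof}
Let $i$ be the type of $Q$. Call a tuple of functions $\vec u$ \emph{good} if $|u_j|\le2^m\chi_{3Q}$ and, for each $j$, there is $\pi(j)\ne j$ such that every cube meeting both $\{u_j\ne0\}$ and $\{u_{\pi(j)}\ne0\}$ is low for $Q$. For a good tuple, Lemma \ref{separated} applies in the cube $3Q$ to $g_j=u_jf_j$, with
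$$
E_j=\{u_j\ne0\},\qquad\mu_i=C\lambda_i(5Q),\qquad\mu_j=C\mu_{j,Q}\quad(j\ne i).
$$
It bounds $|\Lambda(u_0f_0,\dots,u_mf_m)|$ by the right-hand side of (\ref{loc}). We shall express $\Delta_Q$ through good tuples.

By the continuity of $\Lambda$,
\begin{align*}
\Delta_Q={}&\Lambda(f_0\chi_{E_Q},f_1\chi_{3Q},\dots,f_m\chi_{3Q})\\
&+\sum_{P\text{ child of }Q}\Big(\Lambda(f_0\chi_P,f_1\chi_{3Q},\dots,f_m\chi_{3Q})-\Lambda_P\Big).
\end{align*}
The first term comes from a good tuple, by (L1), with $\pi(0)=1$ and $\pi(j)=0$ for $j\ge1$. It is enough to bound the finite partial sums of the series. By (\ref{whitney}), any finite set of children splits into at most $C$ classes in each of which the cubes $3P$ are pairwise disjoint. Fix one class; from now on, $P$ runs over it.

In each variable $j\ge1$ write $\chi_{3Q}=\chi_{2P}+\chi_{3P\setminus2P}+\chi_{3Q\setminus3P}$. The terms in which the last summand never appears add up to $\Lambda_P$. We are left with fewer than $3^m$ sums of the form
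\begin{equation}\label{piece}
\sum_P\Lambda\big(f_0\chi_P,f_1\chi_{A_1(P)},\dots,f_m\chi_{A_m(P)}\big).
\end{equation}
Here $\{1,\dots,m\}$ is partitioned into sets $I$, $J$ and $O\ne\emptyset$, and $A_j(P)$ is $2P$, $3P\setminus2P$ or $3Q\setminus3P$ according as $j$ belongs to $I$, $J$ or $O$. Fix $o\in O$, let $\eps_{j,P}$ be independent random signs, and put
\begin{align*}
u_0&=\sum_P\chi_P\prod_{j\in O}(1+\eps_{j,P})\prod_{j\in I\cup J}\eps_{j,P},\\
u_j&=\sum_P\eps_{j,P}\,\frac{1+\eps_{o,P}}2\,\chi_{2P}&&(j\in I),\\
u_j&=\sum_P\eps_{j,P}\,\chi_{3P\setminus2P}&&(j\in J),\\
u_j&=\chi_{3Q}-\sum_P\eps_{j,P}\,\chi_{3P}&&(j\in O).
\end{align*}

The expectation of $\Lambda(u_0f_0,\dots,u_mf_m)$ equals (\ref{piece}). To check this, expand $u_0$ and fix $P$. Averaging in the signs with $j\in I\cup J$ leaves only the term of $u_j$ with the same $P$. The factors $(1+\eps_{o,P})/2$ are then absorbed by $1+\eps_{o,P}$. Finally, for $j\in O$, the expectation of $(1+\eps_{j,P})u_j$ is $\chi_{3Q}-\chi_{3P}$.

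It remains to see that $\vec u$ is good for every choice of signs. Take $\pi(0)=o$, $\pi(j)=0$ for $j\in J\cup O$, and $\pi(j)=o$ for $j\in I$. If $u_0\ne0$ on $P$, then $u_j=0$ on $2P$ for all $j\in J\cup O$. If $j\in I$ and $u_j\ne0$ on $2P$, then $u_o=0$ on $3P$. So a cube which meets $\{u_j\ne0\}$ and $\{u_{\pi(j)}\ne0\}$ either meets some $P$ and the complement of $2P$, or meets some $2P$ and the complement of $3P$. In both cases it is low, by (L2).
\end{proof}

\subsection{Multilinear case}

We can now prove the main theorem.

\begin{theorem}\label{general}
Let $\Lambda$ be an $(m+1)$-linear form on $L^\infty_c$, and let $\vec\sigma$ be a regular tuple with $\|\vec\sigma\|<\infty$. Then
$$
N(\vec\sigma)\le C\sup\big\{S(\vec\tau):\ \vec\tau\text{ regular},\ \Pi\vec\tau=\Pi\vec\sigma,\ \|\vec\tau\|\le C\|\vec\sigma\|\big\}.
$$
\end{theorem}

\begin{proof}
We may assume that $\fS<\infty$. We use (\ref{telescope}), Lemma \ref{local} and H\"older's inequality for sums, which is valid because $\sum_j1/p_j\ge1$. Together with Lemma \ref{packing}, they give
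\begin{align*}
|\Lambda(f_0,\dots,f_m)|&\lesssim\fS\prod_j\bigg(\int_{\mathbb R^n}H_j\sum_{Q\in\cT}\chi_{3Q}\,\mu_{j,Q}^{q_j-1}\,\sigma_j\bigg)^{1/p_j}\\
&\lesssim\fS\prod_j\bigg(\int_{\mathbb R^n}H_j^{q_j}\sigma_j\bigg)^{1/p_j}.
\end{align*}
By Lemma \ref{maximal}(c), $\int H_j^{q_j}\sigma_j\lesssim\int F_j^{q_j}\sigma_j=\|f_j\|_{j,\sigma_j}^{p_j}$.
\end{proof}

\begin{corollary}\label{all}
Suppose that $S(\vec\tau)\le\varphi(\|\vec\tau\|)$ for every regular $\vec\tau$ with $\Pi\vec\tau=1$. Then
$$
N(\vec\sigma)\le C\varphi(C\|\vec\sigma\|)
$$
for every $\vec\sigma$ with $\Pi\vec\sigma=1$ and $\|\vec\sigma\|<\infty$, regular or not. The same holds if the condition on $\Pi$ is removed from both the hypothesis and the conclusion.
\end{corollary}

\begin{proof}
Let $\sigma_j^k$ be obtained by averaging $\sigma_j$ on the standard dyadic cubes of side $2^{-k}$. These weights are regular and converge to $\sigma_j$ almost everywhere. The average of $\sigma_j^k$ on a cube $R$ is at most $3^n$ times that of $\sigma_j$ on the concentric cube of side $3\max(\ell(R),2^{-k})$. Hence $\|\vec\sigma^k\|\lesssim\|\vec\sigma\|$.

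If $\Pi\vec\sigma=1$, then $\Pi\vec\sigma^k\ge1$ by H\"older's inequality. In that case we divide each $\sigma_j^k$ by $(\Pi\vec\sigma^k)^{1/\Theta}$. This preserves the properties above and makes the product equal to $1$.

By Theorem \ref{general}, $N(\vec\sigma^k)\le C\varphi(C\|\vec\sigma\|)$. We can pass to the limit in (\ref{form}) if the $f_j$ vanish outside a set on which all the quotients $\sigma_j^k/\sigma_j$ tend to $1$ uniformly. The general case follows from Egorov's theorem and the continuity of $\Lambda$.
\end{proof}

\begin{remarks}
The condition $\Pi\vec\sigma=1$ describes the usual one-weight classes.
\begin{enumerate}
\item[(a)] If $r_j=1$ and $\sum_j1/p_j=1$, take $\sigma_j=w_j^{1-p_j'}$ for $j\ge1$ and $\sigma_0=\prod_{j\ge1}w_j^{p/p_j}$, where $p=p_0'$. Then $\|\vec\sigma\|<\infty$ is the multilinear $A_{\vec P}$ condition of \cite{LOPTT}.
\item[(b)] If $m=1$, $r_j=1$, $p_1=p$ and $p_0=q'$, with $p\le q$, then $\vec\sigma=(w^q,w^{-p'})$ gives the classes for fractional integrals used in \cite{LMPT}.
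\item[(c)] General $r_j$ give the limited range classes of \cite{AM,LMO,N}.
\end{enumerate}
\end{remarks}

\subsection{Classical case}

Here $T$ and $T^t$ are linear maps from $L^\infty_c$ to $L^1_{\rm loc}$ such that $\int g\,Tf=\int f\,T^tg$, and $\sigma=w^{1-p'}$.

\begin{theorem}\label{classical}
Let $1<p<\infty$. If one of the following statements holds with the function $\varphi(t)$, then the other two hold with $C\varphi(Ct)$.
\begin{enumerate}
\item[(a)] For every $w\in A_p$, $T:L^p(w)\to L^p(w)$ has norm at most $\varphi(\|w\|_{A_p})$.
\item[(b)] For every $w\in A_p$, both $T:L^p(w)\to L^{p,\infty}(w)$ and $T^t:L^{p'}(\sigma)\to L^{p',\infty}(\sigma)$ have norm at most $\varphi(\|w\|_{A_p})$.
\item[(c)] The inequalities (\ref{test}) hold for every regular $w\in A_p$ and every cube $Q$.
\end{enumerate}
\end{theorem}

\begin{proof}
By duality, (a) implies (b). Recall that, for any weight $v$ and $1<q<\infty$,
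\begin{equation}\label{kolm}
\int_Q|h|\,v\le q'\,v(Q)^{1/q'}\|h\|_{L^{q,\infty}(v)}.
\end{equation}
So (b) gives, for $g\in L^\infty_c$ and regular $w$,
$$
\bigg|\int g\,T(\sigma\chi_Q)\bigg|=\bigg|\int_QT^tg\;\sigma\bigg|\le p\,\varphi(\|w\|_{A_p})\,\sigma(Q)^{1/p}\|g\|_{L^{p'}(\sigma)} .
$$
This is the first inequality in (\ref{test}), and the second is symmetric. Finally, (c) is the hypothesis of Corollary \ref{all} in the model case, and (a) is its conclusion.
\end{proof}

For operators with no transpose, such as maximal operators and square functions, we have the following form. By sublinear we mean that $|T(f+g)|\le|Tf|+|Tg|$ and $|T(cf)|=|c||Tf|$, these functions being measurable and finite almost everywhere.

\begin{theorem}\label{sublinear}
Let $T$ be sublinear and $1<p<\infty$. Suppose that, for every regular $w\in A_p$, the operator $T:L^p(w)\to L^{p,\infty}(w)$ has norm at most $\varphi(\|w\|_{A_p})$, and the first inequality in (\ref{test}) holds for all cubes. Then (\ref{strong}) holds for every $w\in A_p$.
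\end{theorem}

\begin{proof}
Fix $f\in L^\infty_c$. The lattice of measurable functions, modulo null sets, is Dedekind complete. By the Hahn-Banach-Kantorovich theorem (see \cite[Chapter 1]{AB}), there is a linear operator $L$ such that $Lf=|Tf|$ and $|Lh|\le|Th|$ for all $h\in L^\infty_c$. By the hypotheses and (\ref{kolm}), the form $\Lambda(g,h)=\int g\,Lh$ is well defined and satisfies both testing conditions. Apply Corollary \ref{all}.
\end{proof}

\begin{remarks}\label{limits}\
\begin{enumerate}
\item[(a)] Both conditions are needed in parts (b) and (c) of Theorem \ref{classical}. The Hardy operator $Tf(x)=|x|^{-n}\int_{|y|<|x|}f$ is dominated by a multiple of $M$, so its weak-type norm is at most $C\|w\|_{A_p}^{1/p}$. If $w=|x|^{n(p-1)(1-\delta)}$, then $\|w\|_{A_p}\approx\delta^{1-p}$, while $Tf\gtrsim\delta^{-1}f$ for $f=\sigma\chi_{\{|x|<1\}}$. So the strong-type norm is at least a multiple of $\|w\|_{A_p}^{1/(p-1)}$. The transpose of $T$ shows that the other condition cannot be dropped either.
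\item[(b)] Theorem \ref{classical} has no analogue for a single weight, even $w=1$. On $\mathbb R$, let $\psi(x)=x^{-1/2}\chi_{(1,e^k)}(x)$ and $Tf=k^{-1/2}\psi\int f\psi$. Then $T^t=T$, the norm of $T:L^2\to L^{2,\infty}$ is at most $1$, and its norm on $L^2$ is $k^{1/2}$.
\end{enumerate}
\end{remarks}

\subsection{Two weights case}

For a pair $(u,v)$ such that $v$ and $u^{1-p'}$ are weights, write
$$
\|(u,v)\|_{A_p}=\sup_Q\bigg(\frac1{|Q|}\int_Qv\bigg)\bigg(\frac1{|Q|}\int_Qu^{1-p'}\bigg)^{p-1}.
$$
This condition characterizes the weak type of $M$ but not its strong type, and the two-weight extrapolation results in \cite{CST} are accordingly of weak type. With a hypothesis on the transpose we obtain the strong type.

\begin{theorem}\label{twow}
Let $T$ be linear and $1<p<\infty$. Suppose that, for all regular pairs with $\|(u,v)\|_{A_p}=1$, the operators
$$
T:L^p(u)\to L^{p,\infty}(v),\qquad T^t:L^{p'}(v^{1-p'})\to L^{p',\infty}(u^{1-p'})
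$$
have norm at most $A$. Then, for every pair in $A_p$,
$$
\|Tf\|_{L^p(v)}\le CA\,\|(u,v)\|_{A_p}^{1/p}\|f\|_{L^p(u)} .
$$
\end{theorem}

\begin{proof}
Take the exponents of the model case and $\vec\sigma=(v,u^{1-p'})$. By (\ref{kolm}) and homogeneity, $S(\vec\tau)\lesssim A\|\vec\tau\|$ for every regular $\vec\tau$. Now use the last assertion of Corollary \ref{all}.
\end{proof}

The theorem applies, for example, whenever $|Tf|\le Mf$ and $|T^tf|\le Mf$ for all $f$.

\section{Applications}\label{S:appl}

\subsection{Extrapolation from weak type to strong type}

The next result replaces the interpolation step in the scheme of \cite{CST}. It allows the endpoint $q=1$, where a strong-type hypothesis is usually not available.

\begin{theorem}\label{weakextra}
Let $1\le q\le2$. Suppose that, for every $w\in A_q$, both $T$ and $T^t$ map $L^q(w)$ into $L^{q,\infty}(w)$ with norm at most $\varphi(\|w\|_{A_q})$. Then, for $1<p<\infty$ and $w\in A_p$,
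$$
\|Tf\|_{L^p(w)}\le C\varphi\Big(C\|w\|_{A_p}^{\max(1,\frac1{p-1})}\Big)\|f\|_{L^p(w)}.
$$
\end{theorem}

\begin{proof}
Apply (\ref{extra}) to the pairs $(f,y\chi_{\{|Tf|>y\}})$, $y>0$, and to the corresponding pairs for $T^t$. Both operators map $L^2(w)$ into $L^{2,\infty}(w)$ with norm at most $C\varphi(C\|w\|_{A_2})$. Since $\|w^{-1}\|_{A_2}=\|w\|_{A_2}$, Theorem \ref{classical} gives the case $p=2$. A second use of (\ref{extra}) gives the other exponents.
\end{proof}

The Hilbert transform, with $q=2$ and $\varphi(t)=Ct$, shows that the power of $\|w\|_{A_p}$ cannot be lowered.

\subsection{Convolution operators and symmetric operators}

Suppose that $T^t=\pm T$, or that $T^t=JTJ$, where $Jf(x)=f(-x)$. The second identity holds for convolution operators. Let $N_p(t)$ and $W_p(t)$ be the suprema, over $\|w\|_{A_p}\le t$, of the strong-type and the weak-type norms of $T$ on $L^p(w)$.

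\begin{corollary}\label{symmetric}
For such an operator, for $1<p<\infty$ and $t\ge1$,
$$
\max\big(W_p(t),W_{p'}(t^{p'-1})\big)\le N_p(t)\le C\max\big(W_p(Ct),W_{p'}(Ct^{p'-1})\big).
$$
In particular, $W_2(t)\le N_2(t)\le CW_2(Ct)$. Moreover,
$$
N_2(t)^2\le C\sup\bigg\{\frac1{w^{-1}(Q)}\int_Q|T(w^{-1}\chi_Q)|^2w\bigg\},
$$
where the supremum is over all cubes $Q$ and all regular $w$ with $\|w\|_{A_2}\le Ct$.
\end{corollary}

\begin{proof}
The constants $\|w\|_{A_p}$ are invariant under $J$, so $T$ and $T^t$ have the same functions $W_p$. Also, $\|\sigma\|_{A_{p'}}=\|w\|_{A_p}^{p'-1}$. For $p=2$, each inequality in (\ref{test}) becomes the other when $w$ is replaced by $w^{-1}$, or by $Jw^{-1}$. All the assertions now follow from duality and Theorem \ref{classical}.
\end{proof}

Thus every lower bound for the strong type $(2,2)$ of such an operator is also a lower bound for its weak type. We give three instances.
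\begin{enumerate}
\item[(i)] For rough homogeneous singular integrals with bounded angular part, the optimal power of $\|w\|_{A_2}$ in the strong-type inequality is $3/2$ (see \cite{rough}, where the lower bound is credited to Honz\'{\i}k). Hence $3/2$ is also optimal for the weak type.
\item[(ii)] For the commutators of order $k$ of the Hilbert transform with $BMO$ functions, the optimal strong-type power is $k+1$ (see \cite{CPP}). Hence it is also the optimal weak-type power.
\item[(iii)] For the Bochner-Riesz multiplier at the critical index we do not know the optimal power. By Corollary \ref{symmetric}, it is determined by the integrals $\int_Q|T(w^{-1}\chi_Q)|^2w$.
\end{enumerate}

\subsection{Multilinear operators}

Let $r_j=1$ for all $j$. Let $T=T^0$ be an $m$-linear operator with transposes $T^1,\dots,T^m$, so that
$$
\Lambda(f_0,\dots,f_m)=\int_{\mathbb R^n}f_i\,T^i\big((f_j)_{j\ne i}\big),\qquad0\le i\le m .
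$$

\begin{corollary}
Suppose that, for every $\vec\sigma$ with $\Pi\vec\sigma=1$ and every $0\le i\le m$,
$$
\big\|T^i\big((f_j)_{j\ne i}\big)\big\|_{L^{p_i',\infty}(\sigma_i)}\le\varphi(\|\vec\sigma\|)\prod_{j\ne i}\|f_j\|_{j,\sigma_j}.
$$
Then, for the same tuples,
$$
\|T(f_1,\dots,f_m)\|_{L^{p_0'}(\sigma_0)}\le C\varphi(C\|\vec\sigma\|)\prod_{j=1}^m\|f_j\|_{j,\sigma_j}.
$$
\end{corollary}

\begin{proof}
By (\ref{kolm}), $S(\vec\sigma)\lesssim\varphi(\|\vec\sigma\|)$ for regular $\vec\sigma$. Use Corollary \ref{all} and duality.
\end{proof}

Conversely, the conclusion implies each of the $m+1$ hypotheses, by duality. So the optimal strong-type bound of $T$ is the largest of the optimal weak-type bounds of $T$ and its transposes.

\section{The dependence on the weight}\label{S:unif}

Extrapolation theorems assume that the constant in the hypothesis stays bounded when $\|w\|_{A_p}$ does. For operators defined on $L^\infty_c$, this assumption can be removed.

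\begin{theorem}\label{uniform}
Let $1<p<\infty$, and let $\mathcal G$ be a family of pairs of measurable functions $(f,g)$ with $f\in L^\infty_c$. Suppose that for each $w\in A_p$ the least constant $\Phi(w)$ in
$$
\|g\|_{L^{p,\infty}(w)}\le\Phi(w)\|f\|_{L^p(w)},\qquad(f,g)\in\mathcal G,
$$
is finite. Then $\sup\{\Phi(w):\|w\|_{A_p}\le t\}<\infty$ for every $t\ge1$. The same holds with $L^p(w)$ in place of $L^{p,\infty}(w)$.
\end{theorem}

\begin{proof}
Let $B$ be the set of weights with $\|w\|_{A_p}\le t$. Since $\|w\|_{A_p}$ is the least constant $A$ such that
$$
\bigg(\frac1{|Q|}\int_Q|f|\bigg)^pw(Q)\le A\int_Q|f|^pw
$$
for all $f$ and $Q$, the set $B$ is closed under sums and positive multiples. By the same fact for $p'$, it is also closed under $(w_1,w_2)\mapsto(w_1^{1-p'}+w_2^{1-p'})^{1-p}$.

Give $B$ the topology of convergence of both $w$ and $w^{1-p'}$ in $L^1_{\rm loc}$. It is then a complete metric space. The sets $\{\Phi\le k\}$ are closed, by Fatou's lemma and because $f\in L^\infty_c$. By Baire's theorem, there are $w_0\in B$, a cube $Q$, a number $\delta>0$ and an integer $k$ such that $\Phi(v)\le k$ for all $v\in B$ with
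\begin{equation}\label{ball}
\int_Q|v-w_0|+\int_Q|v^{1-p'}-w_0^{1-p'}|<\delta .
\end{equation}

Let $w\in B$ and $\sigma=w^{1-p'}$. Since $\Phi$ is invariant under positive multiples, we may assume that $w(Q)=|Q|$, and then $\sigma(Q)\le t^{p'-1}|Q|$. For $\eps>0$ put
$$
v=\big((w_0+\eps w)^{1-p'}+\eps\sigma\big)^{1-p}\in B .
$$
We claim that (\ref{ball}) holds for some $\eps$ which does not depend on $w$. Indeed, take any sequence $\eps_l\to0$ and any normalized weights $w_l\in B$. Then $\eps_lw_l$ and $\eps_l\sigma_l$ tend to $0$ in $L^1(Q)$, so the corresponding weights $v_l$ tend to $w_0$ in measure on $Q$. Moreover,
$$
v_l\le w_0+\eps_lw_l,\qquad v_l^{1-p'}\le w_0^{1-p'}+\eps_l\sigma_l .
$$
By uniform integrability, the left-hand side of (\ref{ball}) tends to $0$ along this sequence. This proves the claim.

For that value of $\eps$ we have $\Phi(v)\le k$ and
$$
(\eps^{1-p'}+\eps)^{1-p}\,w\le v\le\eps^{1-p}\,w .
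$$
Hence $\Phi(w)\le C_\eps k$, with $C_\eps$ independent of $w$.
\end{proof}

In particular, if $T$ is bounded on $L^p(w)$ for each $w\in A_p$, then statement (a) of Theorem \ref{classical} holds with some finite function $\varphi$. The least such function is determined, up to constants, by the testing conditions (\ref{test}).

\end{document}
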